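\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\id{\operatorname{id}}
\def\re{\operatorname{Re}}
\def\CC{\mathbb C}\def\PP{\mathbb P}\def\RR{\mathbb R}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fg{\mathfrak g}\def\fs{\mathfrak s}
\def\fn{\mathfrak n}\def\fk{\mathfrak k}\def\fp{\mathfrak p}\def\fr{\mathfrak r}
\def\cX{\mathcal X}\def\cY{\mathcal Y}

\title{Local holomorphic mappings preserving Green currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $f,g$ be endomorphisms of $\PP^k$. We prove that a holomorphic germ at a point of the small Julia set of $f$ which pulls the Green current of $g$ back to a positive multiple of that of $f$ is a branch of a preperiodic algebraic correspondence, unless $f$ has a periodic Poincar\'e map. For every $f$ having such a map the statement fails.

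We deduce that a local biholomorphism between basins of homogeneous polynomial maps, given near a point of the Shilov boundary, extends to a proper algebraic correspondence under the same assumption on $f$.
\end{abstract}
\maketitle

\section{Introduction and the main result}

This paper deals with the following question.

Let $f$ and $g$ be holomorphic endomorphisms of $\PP^k$, and suppose that a small piece of the Green current of $f$ is biholomorphic to a piece of the Green current of $g$. Must the biholomorphism be algebraic? Does its existence force a relation between $f$ and $g$?

\medskip
For $k=1$ this is the local rigidity problem of Dujardin, Favre and Gauthier \cite{DFG}, which grew out of work of Levin \cite{Lev} and Levin--Przytycki \cite{LP}. It was solved in \cite{DFG} under additional assumptions, and by Ji and Xie \cite{JX} in general (see also \cite{BH}). The answer is positive except for power, Chebyshev and Latt\`es maps. The proofs depend on Levin's finiteness theorem for local symmetries and on other one-dimensional tools.

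For $k\geq2$ the question has, to our knowledge, remained open. Berteloot and Loeb \cite{BL} treated Green currents which are somewhere smooth and strictly positive. The other results known to us are global. They concern commuting maps (Dinh and Sibony \cite{DS1} for multiplicatively independent degrees, Kaufmann \cite{Kau} for $k=2$, Zhang \cite{Zh2} for general $f$), or equilibrium measures of regular polynomial maps \cite{Zh1}.

We answer the question in every dimension and determine exactly which $f$ have to be excluded. The starting point is an idea of Kosi\'nski \cite{Kos}: a continuous family of analytic discs lying in level sets of a Minkowski functional must degenerate at the Shilov boundary, and this boundary is a set of uniqueness. We apply it to the basin of a lift of $f$ and show that the infinitesimal symmetries of the Green current form a finite-dimensional Lie algebra, although the current need not be smooth anywhere. This leads to a version of Levin's theorem in $\PP^k$.

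In Sections 3 and 4 we obtain an extension theorem of Poincar\'e--Alexander type for basins, and we remove, for these domains, the assumptions at the origin from a theorem of Berteloot and Patrizio \cite{BP}.

\begin{theorem}\label{main}
Let $f,g$ be endomorphisms of $\PP^k$ of degrees $d_f,d_g\geq2$, and assume that $f$ is not special. Let $U\subset\PP^k$ be a domain and $\sigma:U\to\PP^k$ a holomorphic map such that $\sigma^*T_g=cT_f$ near some point of $U\cap J_f$, where $c>0$.

Then $c$ is rational and:
\begin{enumerate}
\item[1)] the graph of $\sigma$ lies in an irreducible $k$-dimensional algebraic set $\cX\subset\PP^k\times\PP^k$ which is preperiodic under $f^a\times g^b$, for some $a,b\geq1$ with $d_f^a=d_g^b$;
\item[2)] $p_2^*T_g=c\,p_1^*T_f$ on the whole regular part of $\cX$, where $p_1,p_2$ are the projections.
\end{enumerate}
If $f$ is special, then 1) fails for some $\sigma$ with $g=f$ and $c=1$.
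\end{theorem}

The terms used here are as follows. Let $\pi:\CC^{k+1}\setminus\{0\}\to\PP^k$ be the projection and let $\hat f$ be a homogeneous polynomial lift of $f$. Put $G_f=\lim d_f^{-n}\log|\hat f^n|$. The basin $\Omega_f=\{G_f<0\}$ is a bounded balanced domain with Minkowski functional $m_f=e^{G_f}$; its Shilov boundary is denoted by $\partial_s\Omega_f$. The \emph{Green current} $T_f$ is defined by $\pi^*T_f=dd^cG_f$. We write $\mu_f=T_f^k$, and $J_f=\operatorname{supp}\mu_f$ is the \emph{small Julia set}. The Fubini--Study form is $\omega$.

A \emph{Poincar\'e map} of $f$ is a holomorphic map $\chi:\CC^k\to\PP^k$, biholomorphic near $0$, such that $\chi(0)\in J_f$ and $f^n\circ\chi=\chi\circ A$. Here $n\geq1$ and $A$ is an automorphism of $\CC^k$ with $A^{-j}z\to0$ for all $z$. We call $f$ \emph{special} if one of its Poincar\'e maps has a period, that is, $\chi(z+v)\equiv\chi(z)$ for some $v\neq0$. For $k=1$ these are the power, Chebyshev and Latt\`es maps, by a theorem of Ritt \cite{Rit}. A very general endomorphism is not special (Example~\ref{gen}).

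\section{Proof of Theorem \ref{main}, with remarks and examples}

Write $d,T,\mu,J$ for $d_f,T_f,\mu_f,J_f$. We use the following known facts; see \cite{DS2} for the first three.
\begin{itemize}
\item[(F1)] $G_f$ is continuous and plurisubharmonic off $0$, and the limit defining it is uniform. We have $f^*T=dT$ and $f^*\mu=d^k\mu$. The probability measure $\mu$ is invariant, mixing and vanishes on pluripolar sets.
\item[(F2)] The repelling periodic points lying in $J$ are dense in $J$ \cite{BD1}.
\item[(F3)] Given $\epsilon>0$, $\mu$-almost every point is the centre of a ball on which $f^n$ has, for large $n$, at least $(1-\epsilon)d^{kn}$ inverse branches whose images have diameters tending uniformly to $0$ \cite{BD2}.
\item[(F4)] $\partial_s\Omega_f=\partial\Omega_f\cap\pi^{-1}(J)$. Indeed, by \cite{BT} the Shilov boundary is the support of $(dd^c\max(G_f,0))^{k+1}$, which is the rotation invariant lift of $\mu$ to $\partial\Omega_f$.
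\end{itemize}
We also need a standard normality argument, going back to Ueda. Let $u$ be continuous and plurisubharmonic on a ball or on $\CC^k$, and let $\tau^*T_g=c\,dd^cu$. Multiplying any lift of $\tau$ by a nowhere zero holomorphic function, we get a lift $\hat\tau$ with $G_g\circ\hat\tau=cu$. Then $|\hat\tau|$ is comparable with $e^{cu}$. Hence:
\begin{itemize}
\item[(F5)] Such maps $\tau$, with $c$ in a compact subset of $(0,\infty)$, form a compact family.
\end{itemize}
If $(dd^cu)^k\neq0$, then $(\tau^*T_g)^k\neq0$, so the Jacobian of $\tau$ is not identically zero.

For a holomorphic vector field $Z$, its \emph{flow} $\exp(tZ)$ and the Lie derivative $L_Z$ are those of the real field $Z+\bar Z$.

Besides \cite{Kos}, the proof borrows several ideas. The polarization in Step 2 is in the spirit of Calabi's rigidity theorem. Rescaling symmetries at a repelling point comes from \cite{Lev}, and normal forms and crystallographic groups were used in this context in \cite{BL,DS1}. The deduction of algebraicity from many coinciding branches is inspired by \cite{DFG}; we carry it out with Siegel's method of auxiliary polynomials.

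\begin{proof}[Proof of Theorem~\ref{main}]
\textit{Step 1. The Shilov boundary argument.} Let $B$ be a coordinate ball meeting $J$, let $s$ be a holomorphic section of $\pi$ over $B$, and put $u=G_f\circ s$. In the coordinates $(z,w)\mapsto e^ws(z)$ the function $G_f$ becomes
$$G(z,w)=\re w+u(z),\qquad (z,w)\in B\times\CC.$$
We claim that \emph{a holomorphic vector field $Y$ on $B\times\CC$ with $YG=0$, in the sense of distributions, is zero.}

Suppose that $Y\neq0$ at a point corresponding to $x_0\in\partial_s\Omega_f$. Choose coordinates $(t,y)\in\CC\times\CC^k$ centred at $x_0$ with $Y=\partial_t$. Since $G$ is real, it depends only on $y$. Let $V=\{|t|<r,\ |y|<r\}$ with $r$ small. As $x_0\in\partial_s\Omega_f$, there are a polynomial $P$ and a point $(t_0,y_0)\in V\cap\overline\Omega_f$ with
$$|P(t_0,y_0)|>\max_{\overline\Omega_f\setminus V}|P|.$$
The disc $\{|t|\leq r\}\times\{y_0\}$ lies in $\overline\Omega_f=\{G_f\leq0\}$ and its boundary misses $V$. This contradicts the maximum principle. Thus for $z\in J$ the map $Y(z,\cdot)$ vanishes on the line $\re w=-u(z)$, hence on $\CC$. By (F1), $Y=0$.

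\smallskip
\textit{Step 2. Finite dimension.} Let $\fa$ be the real vector space of holomorphic fields on $B\times\CC$ whose flows preserve $G$. For a subspace $\fb\subset\fa$, let $r(\fb)$ be the largest dimension of the complex span of $\fb(x)=\{Y(x):Y\in\fb\}$. Suppose that $r=r(\fb)>0$ is attained at $y_0$, and put $\fb'=\{Y\in\fb:Y(y_0)=0\}$. We show that $r(\fb')<r$.

Otherwise there are $Y_1,\dots,Y_r\in\fb'$ which are $\CC$-independent at some point $x_0$. Take $Y_{r+1},\dots,Y_{2r}\in\fb$ which are $\CC$-independent at $y_0$. The $2r$ vectors
$$\big(Y_j(x),\overline{Y_j(y)}\big)\in\CC^{2k+2}$$
are $\CC$-independent at $(x,y)=(x_0,y_0)$. Their minors are holomorphic in $(x,\bar y)$, so one of them does not vanish identically on the diagonal $x=y$. Hence, for Lebesgue almost every $x$, the vectors $Y_1(x),\dots,Y_{2r}(x)$ are $\RR$-independent, and so they form a real basis of the complex span of $\fb(x)$. The gradient of the plurisubharmonic function $G$ is locally integrable and annihilates these vectors almost everywhere. Therefore $YG=0$ for all $Y\in\fb$, contrary to Step 1.

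Since $\fb'$ has codimension at most $2r$ in $\fb$, induction gives $\dim\fa\leq(k+1)(k+2)$.

For a domain $W\subset\PP^k$ meeting $J$, let $\fs(W)$ be the real Lie algebra of holomorphic fields $Z$ on $W$ such that $L_ZT=\kappa(Z)T$ for some $\kappa(Z)\in\RR$. Put $\fg(W)=\ker\kappa$. Take $B\subset W$ as above. If $Z\in\fg(W)$, then $L_Zu$ is pluriharmonic. Writing $L_Zu=-\re b$ with $b$ holomorphic, we get $Z+b\partial_w\in\fa$. Thus $\dim\fs(W)$ is bounded independently of $W$.

Fix $W$ for which this dimension is largest, and write $\fs=\fs(W)$, $\fg=\fg(W)$. By maximality, these algebras do not change when $W$ is replaced by a subdomain meeting $J$. So we may also assume that $\dim_\RR\fg(x)$ is constant on $W\cap J$. If $\fs=0$ we take $W=\PP^k$.

\smallskip
\textit{Step 3. The structure of $\fg$.} Let $p\in W\cap J$ be a repelling point of period $n$ with multipliers $\lambda_1,\dots,\lambda_k$. The Poincar\'e--Dulac theorem gives a Poincar\'e map $\chi$ with $\chi(0)=p$, for which $A$ is a triangular polynomial automorphism whose $j$-th component contains only monomials $z^\alpha$ with $\lambda^\alpha=\lambda_j$. We identify neighbourhoods of $0$ and $p$ by $\chi$. Put $\tilde T=\chi^*T$, so that $A^*\tilde T=d^n\tilde T$.

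Give $z_j$ the weight $\rho_j=\log|\lambda_j|$, and give $z^\alpha\partial_j$ the weight $\langle\alpha,\rho\rangle-\rho_j$. The fields of weight $a$ form a finite-dimensional space on which all eigenvalues of $A_*$ have modulus $e^{-a}$. Now $A_*$ preserves the finite-dimensional space $\fs$ and the form $\kappa$. Decomposing $\fs$ by the moduli of the eigenvalues, we get $\fs=\bigoplus\fs_a$, where $\fs_a$ consists of polynomial fields of weight $a$, and $\kappa(\fs_a)=0$ for $a\neq0$. By $A$-invariance, $L_Z\tilde T=\kappa(Z)\tilde T$ on all of $\CC^k$. Write
$$\fg=\fn\oplus\fk\oplus\fp$$
for the parts of negative, zero and positive weight.

Consider the polynomial maps with nonzero Jacobian whose $j$-th component contains only monomials of weight at most $\rho_j$. They are block triangular and form a Lie group $\mathcal P$ containing $A$, whose Lie algebra is spanned by the fields of weight $\leq0$. Define closed subgroups $H^+\supset H\supset K$ of $\mathcal P$ as follows. The elements of $H^+$ multiply $\tilde T$ by a positive constant, those of $H$ preserve $\tilde T$, and those of $K$ have, in addition, $j$-th component homogeneous of weight $\rho_j$ for every $j$.

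If $\gamma:\CC^k\to\CC^k$ preserves $\tilde T$ and fixes $0$, then $\chi\circ\gamma$ belongs to a compact family by (F5) and sends $0$ to $p$. So each Taylor coefficient of $\gamma$ at $0$ is bounded independently of $\gamma$. In particular $K$ is compact. If $Z$ is a locally nilpotent derivation of $\CC[z]$, then $\exp(tZ)$ is polynomial in $(t,z)$, and the same bound gives
\begin{equation}\label{nil}
Z\in\fg\text{ locally nilpotent},\quad Z(0)=0\quad\Longrightarrow\quad Z=0.
\end{equation}
The elements of $\fn$ are locally nilpotent, and those of $\fk\oplus\fp$ vanish at $0$. So the evaluation $\fn\to\fg(x)$ is bijective for $x=0$. By the choice of $W$ it is bijective for all $x\in J$ near $0$.

We claim that \emph{every nilpotent subalgebra $\fr\subset\fg$ containing $\fn$ equals $\fn$.} For $x\in J$ near $0$ we have $\fr=\fn\oplus\fr_x$, where $\fr_x$ is the subalgebra of fields vanishing at $x$. In the simply connected group of $\fr$, the product map $\exp\fn\times\exp\fr_x\to\exp\fr$ has a polynomial inverse. Indeed, after complexification it is the orbit map of a unipotent group acting on an affine space, with trivial stabilizer and open orbit, and such orbits are closed \cite{Ros}. So for $Z\in\fr$ and small $t$ we have $\exp(tZ)x=\exp(\nu(t))x$, where $\nu:\RR\to\fn$ is a polynomial. The trajectory of $x$ is therefore polynomial in $t$, and for some $l$ we have $(Z^lz_j)(x)=0$, $j=1,\dots,k$. One value of $l$ works on a set of positive $\mu$-measure, so $Z$ is locally nilpotent by (F1). Now \eqref{nil} gives $\fr_0=0$, which proves the claim.

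Applying the claim to $\fn+\RR Z$, we see that
\begin{equation}\label{faith}
\text{no nonzero }Z\in\fk\text{ commutes with }\fn.
\end{equation}
Next let $\mathcal D$ be the derivation of $\fg$ which multiplies each homogeneous field by its weight. On the semisimple algebra $\fg/\operatorname{rad}\fg$ it equals $\operatorname{ad}X$ for some $X$. Since $\mathcal DX=0$, the element $X$ has a representative in $\fk$. The eigenvalues of $\operatorname{ad}X$ are then imaginary, because $K$ is compact, while $\mathcal D$ is diagonalizable over $\RR$. So $\mathcal D$ vanishes on the quotient, and
$$\fn\oplus\fp=\mathcal D(\fn\oplus\fp)\subset\mathcal D(\operatorname{rad}\fg).$$
A derivation maps the radical into the nilradical \cite[Ch.~III]{Jac}. Hence the claim gives $\fp=0$.

Consequently $H^+$ has Lie algebra $\fs$. The identity component of $H$ is $H^0=N\rtimes K^0$, where $N=\exp\fn$ is nilpotent and simply connected.

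\smallskip
\textit{Step 4. Symmetries close to the identity.} Let $p$ be as in Step 3. We prove: \emph{if holomorphic maps $h_i$ tend to $\id$ uniformly near $p$ and $h_i^*T=c_iT$ with $c_i>0$, then for large $i$ we have $h_i=\exp Z_i$, where $Z_i\in\fs$ and $Z_i\to0$.}

Choose a norm in which $A^{-1}$ is a strict contraction near $0$, and a small ball $B$ about $0$. Then $\overline B\subset A(B)$. For $h$ holomorphic near $\overline B$ and multiplying $\tilde T$ by a positive constant, put
$$\Delta(h)=\inf_{\gamma\in H^+}\sup_B|\gamma\circ h-\id|,\qquad Rh=A\circ h\circ A^{-1}.$$
We first show that, for each $\theta>0$,
\begin{equation}\label{contr}
\Delta(Rh)\leq\theta\Delta(h)\quad\text{whenever }\Delta(h)\text{ is small enough.}
\end{equation}
If not, there are such maps $\phi_i$ and numbers $t_i\to0$ with $\Delta(\phi_i)<t_i$ and $\Delta(R\phi_i)>\theta t_i$. Composing $\phi_i$ on the left with an element of $H^+$ changes neither quantity, so we may assume that $|\phi_i-\id|\leq t_i$ on $B$. Then $|R\phi_i-\id|\leq Ct_i$ on $A(B)$. Along a subsequence, $(R\phi_i-\id)/t_i$ converges locally uniformly on $A(B)$ to a holomorphic field $Z$. The currents $((R\phi_i)^*\tilde T-\tilde T)/t_i$ are multiples of $\tilde T$ and tend to $L_Z\tilde T$, so $Z\in\fs$. But then $\exp(-t_iZ)\in H^+$ and $\exp(-t_iZ)\circ R\phi_i-\id=o(t_i)$ on $B$. This contradiction proves \eqref{contr}.

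Let $\Delta(h)$ be small. By \eqref{contr} there are $\gamma_j\in H^+$ such that $\eta_j=\sup_B|\gamma_j\circ R^jh-\id|$ tends to $0$ faster than any geometric sequence. Put $\beta_j=A^{-j}\gamma_jA^j\in H^+$. For large $j$ we have $|\beta_j\circ h-\id|\leq\eta_j$ on $A^{-j}(B)$, and this set contains a ball of radius $C^{-j}$ about $0$. By the Cauchy estimates, every Taylor coefficient of $\beta_j\circ h-\id$ at $0$ tends to zero. So $h'(0)$ is invertible, and the Taylor coefficients of $\beta_j$ at $h(0)$ tend to those of $h^{-1}$. The $\beta_j$ have bounded degrees, hence they converge in $\mathcal P$ to an inverse of $h$. Thus $h\in H^+$.

In particular $h_i\in H^+$ for large $i$, and $h_i\to\id$ in this Lie group. The assertion follows.

\smallskip
\textit{Step 5. If $\fs\neq0$, then $f$ is special.} By (F1) and (F2) we may choose $p$ so that some field in $\fs$ does not vanish at $p$. Then $\fn\neq0$. The group
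$$\Gamma=\{\gamma\in H^0:\chi\circ\gamma=\chi\}$$
is discrete, because $\chi$ is injective near $0$. We show that it is cocompact.

Let $\gamma_i\in H^0$. By (F5) we may assume that $\chi\circ\gamma_i\to\tau$, where $\tau^*T=\tilde T$. Choose a repelling periodic point $q\in J$ near $p$ such that $\tau$ is locally biholomorphic at the corresponding point of $\CC^k$. Near that point the maps $\tau^{-1}\circ\chi\circ\gamma_i$ preserve $\tilde T$ and tend to $\id$. By Step 4 applied at $q$, for large $i$ they equal $\exp Z_i$, with $Z_i\in\fg$ and $Z_i\to0$. By the identity principle, $\chi\circ\gamma_i\circ\exp(-Z_i)=\tau$ on $\CC^k$. So the elements $\gamma_i\exp(-Z_i)$ lie in a single coset $\Gamma\gamma$, and $\Gamma\gamma_i\to\Gamma\gamma$. Thus $\Gamma\backslash H^0$ is compact.

Auslander's theorem \cite{Aus} says that a discrete cocompact subgroup of $N\rtimes C$, where $C\subset\operatorname{Aut}N$ is compact, meets $N$ in a subgroup of finite index. By \eqref{faith} the homomorphism $K^0\to\operatorname{Aut}N$ has finite kernel. Applying the theorem modulo this kernel, we find that $\Lambda=\Gamma\cap N$ has finite index in $\Gamma$. So $\Lambda$ is a cocompact lattice in $N$.

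Take $Z\in\fn\setminus\{0\}$ with $\exp Z\in\Lambda$, and let $Z_a$ be its nonzero component of largest weight. Since $Z_a(0)\neq0$, there is a $j$ with $\rho_j=-a$ such that $Z_az_j$ is a nonzero constant. The components of smaller weight annihilate $z_j$, so $Zz_j$ is the same constant. Hence, with complex time $t$,
$$\Phi(t,y)=\exp(tZ)y,\qquad (t,y)\in\CC\times\{z_j=0\},$$
is an automorphism of $\CC^k$ fixing $0$. The map $\chi\circ\Phi$ is a Poincar\'e map with period $(1,0)$.

\smallskip
\textit{Step 6. Finiteness.} \emph{Let $\fs=0$, let $B$ be a ball meeting $J$ and let $I\subset(0,\infty)$ be compact. Then only finitely many holomorphic maps $\tau:B\to\PP^k$ satisfy $\tau^*T_g=c'T$ with $c'\in I$.}

Otherwise, by (F5), distinct maps $\tau_i$ of this kind converge to another one, $\tau$. Choose a repelling periodic point $p\in B\cap J$ at which $\tau$ is locally biholomorphic. Step 4 gives $\tau^{-1}\circ\tau_i=\id$ near $p$ for large $i$, a contradiction.

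\smallskip
\textit{Step 7. Proof of 1).} Since $f$ is not special, $\fs=0$. Choose balls $U''\Subset U'\Subset U_0$ centred at a point of $J$, such that $\sigma^*T_g=cT$ near $\overline U_0$. Near $\overline U_0$ take a section $s$ of $\pi$, put $u=G_f\circ s$, and take a lift $\hat\sigma$ with $G_g\circ\hat\sigma=cu$.

Let $\epsilon=\mu(U'')/3$ and let $B$ be a ball given by (F3), centred in $J$. Distinct inverse branches of $f^n$ on $B$ have disjoint images, each of measure $d^{-kn}\mu(B)$. Those given by (F3) cover $f^{-n}(B)$ up to a set of measure at most $\epsilon\mu(B)$. By mixing, $\mu(U''\cap f^{-n}(B))\geq2\epsilon\mu(B)$ for large $n$. So for large $n$ at least $\epsilon d^{kn}$ branches $\varphi$ map $B$ into $U'$.

Define $M=M(n)$ by $1\leq d_g^M/d^n<d_g$. Each map $g^M\circ\sigma\circ\varphi$ pulls $T_g$ back to $c\,d_g^Md^{-n}T$. By Step 6 there are a map $\tau$, a number $\epsilon'>0$ and an infinite set $\mathcal N\subset\mathbb N$ such that, for $n\in\mathcal N$,
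\begin{equation}\label{many}
g^M\circ\sigma\circ\varphi=\tau\quad\text{for at least }\epsilon'd^{kn}\text{ branches }\varphi:B\to U'.
\end{equation}
In particular $c'=c\,d_g^Md^{-n}$ does not depend on $n\in\mathcal N$.

Let $\cY$ be the Zariski closure of the graph of $\tau$. It is irreducible. Suppose that $\dim\cY>k$. Below, $c_1,c_2,c_3,C$ are positive constants independent of $D$ and $n$. For large $D$, the forms of bidegree $(D,D)$ restricted to $\cY$ span a space of dimension at least $c_1D^{k+1}$. Vanishing to order $\ell$ at the centre of $B$ imposes at most $\ell^k$ linear conditions. So there is such a form $P$ for which $P(x,\tau(x))$ is not identically zero, and its divisor $Q$ has multiplicity at least $c_2D^{1+1/k}$ at the centre. By Lelong's inequality,
\begin{equation}\label{lel}
\int_B[Q]\wedge\omega^{k-1}\geq c_3D^{1+1/k}.
\end{equation}
The function $\|P\|=|P(x,y)|\,m_f(x)^{-D}m_g(y)^{-D}$ is continuous on $\PP^k\times\PP^k$. For $n\in\mathcal N$ consider the plurisubharmonic function on $U_0$
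$$v_n=\frac{\log|P(\hat f^n\circ s,\hat g^M\circ\hat\sigma)|}{Dd^n}=(1+c')u+\frac{\log\|P\|(f^n,g^M\circ\sigma)}{Dd^n}.$$
Fix $x_1\in B$ outside $Q$. For $n$ large in terms of $P$, we have $v_n\leq(1+c')u+1$ on $U_0$, and $v_n\geq(1+c')u-1$ at the points $\varphi(x_1)\in U'$ given by \eqref{many}. So these $v_n$ lie in a bounded subset of $L^1_{loc}(U_0)$ which does not depend on $D$ or $P$. The forms $\omega_n=d^{-n}(f^n)^*\omega$ have uniformly bounded potentials. The Chern--Levine--Nirenberg inequality, together with \eqref{many} and \eqref{lel}, gives
$$C\geq\int_{U'}dd^cv_n\wedge\omega_n^{k-1}\geq\frac{\epsilon'd^{kn}}{Dd^n\,d^{(k-1)n}}\int_B[Q]\wedge\omega^{k-1}\geq\epsilon'c_3D^{1/k}.$$
This is false for large $D$. Hence $\dim\cY=k$.

Let $\cX$ be the Zariski closure of the graph of $\sigma$. By \eqref{many} and the identity principle, the finite map $f^n\times g^M$ sends $\cX$ onto $\cY$ for each $n\in\mathcal N$. So $\dim\cX=k$. Fix $n<n'$ in $\mathcal N$ and put
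$$a=n'-n,\qquad b=M(n')-M(n),\qquad\Psi=f^a\times g^b.$$
Then $d^a=d_g^b$ and $\Psi(\cY)=\cY$. All the sets $\Psi^j(\cX)$ are irreducible components of $(f^n\times g^M)^{-1}(\cY)$, so there are finitely many of them. This proves 1).

\smallskip
\textit{Step 8. Proof of 2).} Put $\delta=d^a$. Let $\tilde\cY$ be a desingularization of $\cY$, and let $\psi$ be the rational self-map of $\tilde\cY$ induced by $\Psi$. The generically finite map $p_1$ semiconjugates $\psi$ to $f^a$, so both have dynamical degrees $1,\delta,\dots,\delta^k$ \cite{DN}. When the topological degree is strictly the largest, the iterated preimages of all points outside a pluripolar set equidistribute towards one measure \cite{Gue}. Averaging over the point against $p_1^*\omega^k$, we see that this measure is a positive multiple of $(p_1^*T)^k$.

The current $S=p_2^*T_g-c'p_1^*T$ satisfies $\psi^*S=\delta S$ where $\psi$ is holomorphic. After removing a proper analytic subset, the graph of $\tau$ is an open set $O\subset\tilde\cY$. It has positive $(p_1^*T)^k$-measure, and $S=0$ on it. Every point outside a pluripolar set is therefore the image of a point of $O$ under an iterate of $\psi$ which is locally biholomorphic there. So the support of $S$ is pluripolar. Both terms of $S$ have continuous potentials and put no mass on such sets. Hence $S=0$.

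It follows that
$$c'=\int p_2^*\omega\wedge p_1^*\omega^{k-1}\Big/\int p_1^*\omega^k,$$
so $c'$ and $c$ are rational. Pulling the identity $S=0$ back by $f^n\times g^M$ gives 2).

\smallskip
\textit{Step 9. Special maps.} Let $\chi$ be any Poincar\'e map with a period $v\neq0$. The maps $\gamma_j(z)=A^{-j}(A^jz+v)$ preserve $\chi^*T$, and $0\neq\gamma_j(0)\to0$. So the maps $\chi\circ\gamma_j\circ\chi^{-1}$ form an infinite family preserving $T$ on a fixed ball about $\chi(0)$. By Step 6, $\fs\neq0$. As at the beginning of Step 5, there is then a nonzero $Z\in\fg$.

For small $t$ the maps $\sigma_t=\exp(tZ)$ preserve $T$ on a fixed ball $U$ meeting $J$. Suppose that 1) holds for $\sigma_t$. The union of the forward images of $\cX$ is algebraic of dimension $k$, so its fibres under $p_1$ are finite outside a proper algebraic subset of $\PP^k$. Choose a periodic point $q\in U$ outside this subset with $Z(q)\neq0$. Then $\sigma_t(q)$ is preperiodic. There are only countably many preperiodic points, and for each such $q$ the map $t\mapsto\sigma_t(q)$ has discrete fibres. So 1) holds for at most countably many $t$.
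\end{proof}

\begin{remark}\label{equiv}
Steps 5 and 9 show that $f$ is special exactly when $\fs\neq0$. Step 6 is thus a version of Levin's finiteness theorem for Green currents, with the best possible hypothesis.

Special maps need not be postcritically finite. For any endomorphism $h$ of $\PP^{k-1}$ of degree $d$, the Green current of $[x:t]\mapsto[\hat h(x):t^d]$ is invariant under rotations of $t$, so this map is special.
\end{remark}

\begin{remark}\label{int}
\emph{A special map has a repelling periodic point in $J$ with a multiplier which is an algebraic integer.} Indeed, in Step 5 we have $A\Lambda A^{-1}\subset\Lambda$, and the image of $\Lambda$ in $N/[N,N]$ is a lattice by Malcev's theorem. So the eigenvalues of $A_*$ on $\fn/[\fn,\fn]$ are algebraic integers. Evaluation at $0$ embeds $\fn$ in $\CC^k$ and intertwines $A_*$ with $A'(0)$. Hence these eigenvalues are among the numbers $\lambda_j,\bar\lambda_j$.
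\end{remark}

\begin{example}\label{gen}
Let $q$ be a prime not dividing $d$, and let $h(z)=z^d+q^{-d}$. Every finite periodic point of $h$ has $q$-adic absolute value $q$, since all other orbits escape. So the multipliers of the finite cycles are not algebraic integers. The multiplier at $\infty$ is $0$.

Let $f$ be the map induced by $h$ on $\PP^k=\operatorname{Sym}^k\PP^1$. Consider a periodic divisor $\sum n_xx$, and an iterate of $h$ fixing each $x$ with multiplier $\lambda_x$. In local coordinates given by power sums, the corresponding iterate of $f$ has triangular derivative with eigenvalues $\lambda_x^j$, $1\leq j\leq n_x$. So no multiplier of $f$ is a nonzero algebraic integer, and $f$ is not special.

For fixed $n$ and $\lambda$, the endomorphisms of degree $d$ whose $n$-th iterate has a fixed point with multiplier $\lambda$ form a Zariski closed set. By Remark~\ref{int} and this example, the special maps lie in a countable union of proper algebraic subsets.
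\end{example}

\begin{remark}
For $k=1$, Ji and Xie \cite{JX} also treat measures which are only equivalent, when the Julia set is not smooth. We make no claim for $k\geq2$ about maps which preserve only $\mu_f$ or its class. In the next section, however, the hypothesis concerns sets alone.
\end{remark}

\section{Basins of attraction}

Let $E=\sum x_j\partial_{x_j}$ be the Euler field on $\CC^{k+1}$. The flow of $iE$ preserves every balanced domain. For the basin of a non-special map there are no other such flows near the Shilov boundary.

\begin{proposition}\label{tang}
Assume that $f$ is not special. Let $V$ be a domain meeting $\partial_s\Omega_f$, and let $Y$ be a holomorphic field on $V$ whose local flow preserves $\partial\Omega_f$. Then $Y\in\RR\,iE$.
\end{proposition}

\begin{proof}
Choose $x\in V\cap\partial_s\Omega_f$ over a repelling point $p$ of period $n$. A unimodular multiple $F$ of $\hat f^n$ fixes $x$. Let $\chi$ and $A$ be as in Step 3, and let $s$ be a lift of $\chi$ near $0$ with $s(0)=x$. In the coordinates $(z,w)\mapsto e^ws(z)$ we have
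$$E=\partial_w,\qquad\partial\Omega_f=\{\re w+u(z)=0\},\qquad F(z,w)=(Az,d^nw+h(z)),$$
where $h(0)=0$. Give $w$ the weight $\rho_0=\log d^n$.

Replacing $s$ by $e^\beta s$ adds $d^n\beta-\beta\circ A$ to $h$. This operator is invertible on polynomials of any given weight other than $\rho_0$, so the terms of $h$ of weight less than $\rho_0$ can be removed. The part $h_+$ of weight greater than $\rho_0$ is removed by the convergent series $\beta=\sum_{j\geq1}d^{n(j-1)}h_+\circ A^{-j}$. So we may assume that $F$ is weighted homogeneous. Then $F$ is the product of $\operatorname{diag}(e^{\rho_j})$ and a commuting polynomial automorphism whose positive and negative powers have bounded degrees and polynomially growing coefficients.

Call a field \emph{tangent} if its local flow preserves $\partial\Omega_f$. Tangent fields form a real vector space, by Trotter's formula. Tangency is preserved by locally uniform limits, by $F_*$ and by imaginary translations of $w$, hence also by $Y\mapsto i\,\partial Y/\partial w$.

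Put $L=\RR\,i\partial_w$ and suppose that $Y\notin L$. After subtracting an element of $L$, we may assume that the component $Y_a$ of $Y$ of lowest weight is not in $L$. The line $L$ is $F_*$-invariant, so the distance $t_j$ from $F^j_*Y_a$ to $L$, measured on coefficients, is at least $j^{-C}e^{-aj}$ for large $j$. On the other hand $F^j_*(Y-Y_a)=O(e^{-(a+\eta)j})$ near $0$, for some $\eta>0$. So for suitable $\ell_j\in L$, a subsequence of $(F^j_*Y-\ell_j)/t_j$ converges to a tangent polynomial field outside $L$.

Apply $i\,\partial/\partial w$ to this field as long as the result stays outside $L$. We end with a tangent field
$$Y'=Z(z)+(\kappa w+b(z))\partial_w\notin L,\qquad\kappa\in\RR,$$
where $Z$ is a field in the variables $z$. Its flow has the form $(z,w)\mapsto(\exp(tZ)z,\,e^{\kappa t}w+b_t(z))$. Tangency means that
$$u\circ\exp(tZ)=e^{\kappa t}u-\re b_t.$$
Thus $Z\in\fs$, and $Z=0$ by Remark~\ref{equiv}. Since $u$ is not pluriharmonic, $\kappa=0$. Then $\re b=0$, so $Y'\in L$. This is a contradiction.
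\end{proof}

\begin{theorem}\label{basin}
Let $f,g$ be as in Theorem~\ref{main}, with $f$ not special. Let $V\subset\CC^{k+1}$ be a domain meeting $\partial_s\Omega_f$, and let $\Sigma:V\to\CC^{k+1}$ be an injective holomorphic map with $\Sigma(V\cap\Omega_f)=\Sigma(V)\cap\Omega_g$.

Then the graph of $\Sigma$ lies in an irreducible algebraic set $\hat\cX$ of dimension $k+1$, and there is a rational number $c>0$ such that
$$m_g(y)=m_f(x)^c\quad\text{for all }(x,y)\in\hat\cX.$$
In particular, $\Sigma$ extends to a proper holomorphic correspondence between $\Omega_f$ and $\Omega_g$.
\end{theorem}

\begin{proof}
Proposition~\ref{tang}, applied to $\Sigma^*(iE)$, gives $\Sigma_*E=cE$ with $c\in\RR\setminus\{0\}$. So near a point of $\partial_s\Omega_f$ we have $\Sigma(e^ws(z))=e^{cw}\hat\sigma(z)$, where $s$ is a local section of $\pi$. As $\Sigma$ maps boundary to boundary, $G_g\circ\hat\sigma=c\,G_f\circ s$. As it maps interior to interior, $c>0$. Theorem~\ref{main} now applies to $\sigma=\pi\circ\hat\sigma$. We keep the notation of Steps 7 and 8, and write $c'=l_1/l_2$ with $l_1,l_2\in\mathbb N$.

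On $\tilde\cY$ consider the line bundle $\mathcal L=p_2^*\mathcal O(-l_2)\otimes p_1^*\mathcal O(l_1)$, with the metric in which $y^{\otimes l_2}\otimes x^{\otimes(-l_1)}$ has norm $m_g(y)^{l_2}m_f(x)^{-l_1}$. This metric is flat by Step 8. Let $\vartheta:H_1(\tilde\cY,\mathbb Z)\to S^1$ be its monodromy. The lifts $\hat f^a$ and $\hat g^b$ define an isometry $\mathcal L^{\otimes\delta}\simeq\psi^*\mathcal L$ off the indeterminacy set of $\psi$, which has codimension at least two. So $\vartheta$ is trivial on the image of $\psi_*-\delta$.

The number $\delta$ is not an eigenvalue of $\psi_*$. Otherwise, by the Hodge decomposition, $\psi^*\alpha=\delta\alpha$ for a holomorphic $1$-form $\alpha\neq0$. The integral $I=\int i\alpha\wedge\bar\alpha\wedge p_1^*\omega^{k-1}$ is positive, and pulling it back by $\psi$ would give $\delta^kI=\delta^2\delta^{k-1}I$.

Hence $\vartheta$ has finite order. Multiplying $l_1$ and $l_2$ by this order, we obtain a global holomorphic section $\xi$ of $\mathcal L$ of norm one. It is algebraic, since $\tilde\cY$ is projective.

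Put $x'=\hat f^n(e^ws(z))$ and $y'=\hat g^M(e^{cw}\hat\sigma(z))$. Then $(\pi x',\pi y')\in\cY$. We restrict $z$ to a small ball on which this point lies in the locus where $\tilde\cY\to\cY$ is an isomorphism. The vector $y'^{\otimes l_2}\otimes x'^{\otimes(-l_1)}$ depends holomorphically on $(z,w)$ and has norm one. So it equals $\zeta\,\xi(\pi x',\pi y')$ for a constant $\zeta$ with $|\zeta|=1$. This equation and the condition $(\pi x',\pi y')\in\cY$ define a quasi-projective set of dimension $k+1$. On its closure, $m_g(y')^{l_2}=m_f(x')^{l_1}$ by continuity.

Let $\hat\cX$ be the Zariski closure of the graph of $\Sigma$. The finite map $\hat f^n\times\hat g^M$ sends $\hat\cX$ into the closure just described. So $\dim\hat\cX=k+1$, and $m_g(y)=m_f(x)^c$ on $\hat\cX$. This equality makes both projections of $\hat\cX\cap(\Omega_f\times\Omega_g)$ proper.
\end{proof}

\begin{remark}
The domain $V$ has to meet the Shilov boundary. Over the Fatou sets, $\partial\Omega_f$ and $\partial\Omega_g$ are locally equivalent to a real hyperplane, so there are transcendental local equivalences between them. The assumption on $f$ cannot be dropped either, as the polydisc shows.
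\end{remark}

\section{An application to the theorem of Berteloot and Patrizio}

Berteloot and Patrizio \cite{BP} proved that a proper holomorphic map $\Sigma$ between bounded balanced domains is homogeneous if both $\Sigma$ and its lowest homogeneous part vanish exactly at the origin. This was extended to quasi-balanced source domains in \cite{Kos}. For basins of non-special maps neither assumption is needed. The use of tangent fields in such questions goes back at least to \cite{Ber}.

\begin{corollary}
If $f$ is not special, then every proper holomorphic map $\Sigma$ from $\Omega_f$ to a bounded balanced domain $D\subset\CC^{k+1}$ is a homogeneous polynomial map.
\end{corollary}

\begin{proof}
We have $r\overline\Omega_f\subset\Omega_f$ for $0<r<1$. By Bell's theorem \cite{Bel}, a proper holomorphic map from a bounded balanced domain with this property to a bounded balanced domain extends holomorphically past the closure. By (F1) and (F4), the extension of $\Sigma$ is biholomorphic on a ball $V$ about some point of $\partial_s\Omega_f$.

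Put $Y=\Sigma^*(iE)$ on $V$. A trajectory of $Y$ starting in $\Omega_f$ stays in $\Sigma^{-1}(D)$. It cannot reach $\partial\Omega_f$, because $\Sigma(\partial\Omega_f)\subset\partial D$. So the local flow of $Y$ preserves $\Omega_f$ in both directions of time, and hence it preserves $\partial\Omega_f$. By Proposition~\ref{tang}, $\Sigma'(x)x=c\,\Sigma(x)$ on $V$ for a constant $c$. This identity extends to $\Omega_f$, and comparing Taylor series at $0$ shows that $\Sigma$ is homogeneous of degree $c$.
\end{proof}

\end{document}
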